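# Symplectic statistics on quantum graphs in the limit of high spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that random spin rotations generate random-matrix statistics on graphs whose spinless spectra have none. On a fixed rose with infinitely many weighted loops, the local spectral statistics converge to those of the CSE as the spin tends to infinity through half-integers, and to those of the COE through integers. This determines the form factor at all times. With equal weights and random bond phases the same holds up to a random local density. The new ingredient is a fourth-moment bound for spin rotations, derived from the decay of $6j$-symbols.

## 1 Introduction

The conjecture of Bohigas, Giannoni and Schmit [1] assigns symplectic statistics to chaotic systems with half-integer spin and time-reversal symmetry. Bolte and Harrison [2] explained how these statistics arise on quantum graphs. Averaging over spin-$1/2$ rotations multiplies a pair of orbits that differ at $m-1$ self-intersections by $(-1/2)^{m-1}$. This turns the small-$\tau$ series of the COE form factor into that of the CSE, and the calculation extends to higher spin [2, 3]. The conclusion rests on two premises: the graph without spin has COE statistics, and the $\tau^m$-term comes from those pairs alone.

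Later periodic-orbit [4] and supersymmetric [5] derivations go further, but they are not proofs; see [6, 7] for the present state of the subject. They also need rapid classical mixing. Without it spin $1/2$ is not enough: Harrison and Winn [8] found intermediate statistics on the rose graph.

Here we remove both premises in the limit of high spin, and prove convergence of the whole local point process on roses. The result also bears on a problem of Gamburd, Jakobson and Sarnak [9]. They observed numerically that a generic finite sum of rotations has GOE or GSE spacings in the spin-$s$ representation as $s\to\infty$, and obtained the Gaussian ensembles when the number of rotations tends to infinity first. Theorem 1 proves their spacing law for a fixed, countably supported probability measure on $\mathrm{SU}(2)$. We know of no earlier proof for a fixed sum of rotations. Fixed spin, and a fixed finite number of rotations, are not covered.

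The proof follows the resolvent along characteristics, as von Soosten and Warzel do [10]. It then uses a Lindeberg replacement [11] and the characterisation of $\mathrm{Sine}_\beta$ by Bourgade and Huang [12].

## 2 The form factor

A rose has one vertex and $B\le\infty$ loops. Loop $b$ carries a weight $w_b>0$, with $\sum w_b=1$, a phase $\phi_b$, and a rotation $g_b\in\mathrm{SU}(2)$. The $g_b$ are independent and Haar distributed. Let $R$ be the spin-$s$ representation, $d=2s+1$ and $R_b=R(g_b)$. Let $\omega$ be the unit vector with entry $(w_b/2)^{1/2}$ at both ends of loop $b$. The $S$-matrix is

$$\mathbb S=\big((2\omega\omega^T-1)\otimes 1\big)\mathcal P,\qquad \mathcal P=\bigoplus_b e^{i\phi_b}\begin{pmatrix}0&R_b^{-1}\\R_b&0\end{pmatrix}.$$

For equal weights and $s=1/2$ this is, up to conjugation, the matrix of [2] with Neumann vertex scattering. For half-integer $s$ we count Kramers pairs once and set $\beta=4$, $N=d/2$. For integer $s$ we set $\beta=1$, $N=d$. The limit $s\to\infty$ is taken within one class.

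Put $\mathcal P_\theta=e^{-i\theta}\mathcal P$. The equation $\mathbb S\psi=e^{i\theta}\psi$ reads $(1+\mathcal P_\theta)\psi=2\omega u$ with $u=\omega^T\mathcal P_\theta\psi\in\mathbb C^d$. If $\inf_b|\sin(\phi_b-\theta)|>0$ we can eliminate $\psi$, which identifies the eigenspace with the kernel of

$$\mathcal M(\theta)=\sum_b w_b\frac{R_b+R_b^{-1}-2\cos(\phi_b-\theta)}{\sin(\phi_b-\theta)}.\tag{2.1}$$

When all $\phi_b=0$, the eigenphases in $(0,\pi)$ are therefore given by $\cos\theta_j=\lambda_j$, the eigenvalues of

$$H=\sum_b a_bX_b,\qquad X_b=(R_b+R_b^{-1})/\sqrt2,\tag{2.2}$$

with $a_b=w_b/\sqrt2$.

Let $\hat H$ be the sum (2.2) in the regular representation of the free group on the $g_b$. Let $\mu$ be its spectral measure and $m(z)$ the Stieltjes transform of $\mu$. Call $E$ a *bulk energy* if $m(E+i0)$ exists and $\rho(E)=\pi^{-1}\operatorname{Im}m(E+i0)>0$. By Lemma 3 below, $\mu$ has a bounded density, so $\mu$-almost every energy is a bulk energy. We write $\mathrm{Sine}_\beta$ for the local limit of the COE or CSE at unit density.

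**Theorem 1.** *There is an absolute constant $\alpha_0>1$ with the following property. Fix an infinite rose with $\phi_b=0$ and $w_b\asymp b^{-\alpha}$, where $1<\alpha\le\alpha_0$, and let $s\to\infty$.*

1. *At every bulk energy the points $x_j=N\rho(E)(\lambda_j-E)$ converge in law to $\mathrm{Sine}_\beta$.*
2. *The empirical distribution of the spacings of the unfolded levels $N\mu((-\infty,\lambda_j])$ converges in probability to the spacing law of $\mathrm{Sine}_\beta$.*

Take a smooth, compactly supported window $\chi$ with $\int\chi^2=1$. By part 1, the form factor

$$K_L(\tau)=\frac1L\Big|\sum_j\chi(x_j/L)\,e^{2\pi i\tau x_j}\Big|^2$$

converges in law to that of $\mathrm{Sine}_\beta$. For $\beta=4$ the mean of this limit tends, as $L\to\infty$, to

$$K_{\rm CSE}(\tau)=\begin{cases}\frac\tau2-\frac\tau4\log|1-\tau|,&0<\tau<2,\ \tau\ne1,\\ 1,&\tau\ge2,\end{cases}$$

whose Taylor series is the one in [2]. For $\beta=1$ it tends to $K_{\rm COE}(\tau)$. The expectation is taken after the limit $s\to\infty$.

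The second result concerns the phase ensemble of [2].

**Theorem 2.** *Let $w_b=1/B$ with $d\le B<\infty$, and let the $\phi_b$ be independent and uniform. As $s\to\infty$, the unfolded eigenphases $BN\theta_j/\pi$ converge in law to a $\mathrm{Sine}_\beta$ process dilated to an independent random density $\varrho\ge0$. The limit is empty when $\varrho=0$, and $\mathbb P(\varrho>0)>0$.*

The density $\varrho$ is identified in section 3.7.

## 3 Spin contributions to the spectral statistics

Write $\langle A\rangle=\operatorname{tr}A/d$ and $\|A\|_p=\langle|A|^p\rangle^{1/p}$, and let $\|A\|$ be the operator norm. Let $A\mapsto\tilde A$ be time reversal, the transposition that sends $R(g)$ to $R(g)^{-1}$. With $c=(-1)^{2s}$, Schur orthogonality gives, for $X$ distributed as $X_b$,

$$\mathbb EX=0,\qquad \mathbb E\,XAX=\langle A\rangle+\frac cd\tilde A,\qquad \mathbb E|\langle XA\rangle|^2\le\frac{2}{d^2}\|A\|_2^2 .\tag{3.1}$$

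These are the spin-$s$ form of the identities in [2]. They say that $X$ has the mean and covariance of a GOE or GSE matrix $W$ with density proportional to $\exp(-\frac d4\operatorname{tr}W^2)$.

Both theorems follow from a statement about (2.2). We allow real, summable weights that depend on $d$, and put

$$H_n=\sum_{b\le n}a_bX_b,\qquad t_n=\sum_{b>n}a_b^2.$$

**Theorem 3.** *There is an absolute constant $\varsigma>0$ with the following property. Suppose that the weights converge in $\ell^2$ to a non-zero sequence, and that uniformly in $n$ and $d$*

$$|a_n|\lesssim(t_n+1/d)^{1-\varsigma}.\tag{3.2}$$

*Let $E_d\to E$, a bulk energy for the limiting weights.*

*(a) The points $N\rho(E)(\lambda_j-E_d)$ converge in law to $\mathrm{Sine}_\beta$.*

*(b) Let $Y$ be a fixed Hermitian polynomial in finitely many $R_b^{\pm1}$, and let $P$ be the spectral projection of $H$ onto $|\lambda-E_d|\le x/d$, with $x$ fixed. Then $\|P(Y-\kappa_Y)P\|\to0$ in probability, where $\kappa_Y$ is defined in Lemma 3.*

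By (3.2), infinitely many limiting weights are non-zero. For each $d$ we may assume that the sum is finite, by dropping a tail of norm at most $d^{-2}$.

We add the loops one at a time and follow the resolvent at distance $\eta\asymp t_n$ from the real axis. Since $a_n$ can exceed $\eta$, a loop is not a small perturbation in operator norm. Its effect is controlled instead by a fourth moment, which we study first.

### 3.1 Averaging over four spin rotations

Under conjugation the $d\times d$ matrices decompose into irreducible spaces $V_0,\dots,V_{d-1}$, with $\dim V_l=2l+1$. Let $A_l$ be the component of $A$ in $V_l$. Let $T_{nk}$ be a basis of $V_n$ that is orthonormal for the trace. The map $A\mapsto\frac d{2n+1}\sum_kT_{nk}AT_{nk}^*$ is unital and completely positive. It acts on $V_l$ as the scalar [13, 14]

$$r_n(l)=(-1)^{2s+n+l}d\begin{Bmatrix}s&s&n\\s&s&l\end{Bmatrix}={}_4F_3\!\left(\begin{matrix}-n,\,n+1,\,-l,\,l+1\\1,\,1+d,\,1-d\end{matrix};1\right).$$

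Thus $|r_n(l)|\le1$ and $r_n(l)=r_l(n)$. For Hermitian $A$, Schur's lemma gives

$$\mathbb E\langle(ARAR^*)^2\rangle=\sum_{l,n}r_n(l)\,\|A_l\|_2^2\,\|A_n\|_2^2.\tag{3.3}$$

Fix $l$ and put $p_n=n(d^2-n^2)$ and $\lambda=2l(l+1)$. The recurrence and normalisation of these Racah polynomials are [14, §9.2]

$$p_{n+1}(r_{n+1}-r_n)-p_n(r_n-r_{n-1})=-\lambda(2n+1)r_n,\qquad \sum_n(2n+1)r_n^2=\frac{d^2}{2l+1}.\tag{3.4}$$

**Lemma 1.** *Let $\nu=(d^2-l(l+1))^{1/2}$ and $\sigma=l\nu/d^2$. There is $c_0>0$ such that $|r_n(l)|\lesssim(n\sigma+n^2/d)^{-c_0}$ for $1\le n\le l$.*

*Proof.* We use Prüfer variables. Put

$$q_n=2n(\nu^2-n^2),\qquad k_n=\lambda nq_n,\qquad j_n=p_n(r_n-r_{n-1})-\lambda nr_n.$$

By (3.4), $j_{n-1}=p_n(r_n-r_{n-1})+\lambda nr_{n-1}$. For $1\le n<\nu$, substitution gives

$$\xi_n:=r_n-\frac{ij_n}{\sqrt{k_n}}=e^{i\omega_n}\Big(r_{n-1}-\frac{ij_{n-1}}{\sqrt{k_n}}\Big),\qquad\tan^2\frac{\omega_n}2=\frac{l(l+1)}{\nu^2-n^2}.$$

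So $\xi_{n+1}$ is obtained from $\xi_n$ by multiplying the imaginary part by $(k_n/k_{n+1})^{1/2}$ and then rotating. We have $|\xi_1|=1$, and $|\xi_n|$ does not increase while $n\le\nu/\sqrt2$, since $k_n$ increases there.

For $n+1\le\nu/2$ we have $1-k_n/k_{n+1}\asymp1/n$ and $\sin\omega_n\asymp\sigma$. If $\sigma$ is small, these $\omega_n$ are all near $0$ or all near $\pi$. The argument of $\xi_n$ advances by $\omega_{n+1}+O(1/n)$. Hence, once $n\ge C/\sigma$, every run of $\lceil C/\sigma\rceil$ indices contains a fixed proportion with $|\operatorname{Im}\xi_n|\gtrsim|\xi_n|$. Each such index reduces $\log|\xi_n|$ by an amount of order $1/n$. For a small $c'>0$ this gives

$$|\xi_n|\lesssim(n\sigma)^{-c'},\qquad n\le\nu/\sqrt2.$$

If $l\le d/2$, this covers every $n\le l$, and $n^2/d\lesssim n\sigma$. Suppose now that $l>d/2$, so that $\sigma\asymp\nu/d$.

The sequence $\psi_n=(-1)^nr_n$ satisfies

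$$p_{n+1}(\psi_{n+1}-\psi_n)-p_n(\psi_n-\psi_{n-1})=-(q_n+q_{n+1})\psi_n.\tag{3.5}$$

Since $p_d=0$ and $q_n\le0$ for $n\ge\nu$, downward induction shows that $|\psi_n|$ is non-increasing for $n\ge\nu-1$. The normalisation then gives $r_n^2\lesssim d/n^2$ for $n\ge2\nu$.

It remains to bound $r_n$ by a negative power of $\Theta=\nu^2/d$ for $n>\nu/\sqrt2$. We may assume that $\Theta$ is large. Put $\delta=\Theta^{-c'}$ and $n_1=\lfloor(1-\delta)\nu\rfloor$. The inequality $|\xi_{n+1}|^2\le\max(1,k_n/k_{n+1})|\xi_n|^2$ gives

$$r_n^2\lesssim\Theta^{-2c'}/\delta=\delta,\qquad \nu/\sqrt2<n\le n_1.$$

Let $M=\max_{n\ge n_1}|\psi_n|$, attained at some $n_0\le\nu$. On $[n_1,\nu]$ we have $p_n\gtrsim\nu d^2$ and $|q_n|+|q_{n+1}|\lesssim\delta\nu^3$. Summing (3.5) twice, downwards from $n_0$, gives

$$|\psi_{n_0-j}|\ge M(1-Cj^2\delta\nu^2/d^2)\qquad(n_0-j\ge n_1).$$

So either $|\psi_{n_1}|\ge M/2$, or $|\psi_n|\ge M/2$ at $\gtrsim d/(\nu\sqrt\delta)$ indices $n\asymp\nu$. In the second case the normalisation gives $M^2\lesssim\sqrt\delta$. In both cases $M$ is bounded by a negative power of $\Theta$. ∎

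For $1/d\le y<1$, let $\ell$ be the power of two in $[dy^{1/3},2dy^{1/3})$. Cut the eigenbasis of $J_z$ into consecutive blocks of length $\ell$, the last possibly shorter. Write $\sum_P$ for the sum over the block projections, averaged over the direction of the $z$-axis. Define

$$\mathcal D_y(A)=\sum_P\langle PAPA\rangle\le\|A\|_2^2,\qquad \mathcal Q_y(A)=\sum_P\langle PA\rangle^2\le\|A\|_1^2 .$$

Both are non-negative quadratic forms on Hermitian matrices, and both are increasing on positive matrices. The partitions are nested, so $\mathcal D_y$ increases with $y$.

**Lemma 2.** *There is $c_1>0$ such that, for $A\ge0$,*

$$\mathbb E\langle(AX)^4\rangle\lesssim\mathcal D_y(A)^2+y^{c_1}\|A\|_2^4+y^{-4/5}\langle A\rangle^2\|A\|_2^2,\tag{3.6}$$

$$\mathcal Q_y(A)\lesssim y^{0.64}\|A\|\langle A\rangle+y^{0.01}\langle A\rangle^2 .\tag{3.7}$$

*Proof.* By the triangle inequality for $\|A^{1/2}XA^{1/2}\|_4$, the left side of (3.6) is at most four times (3.3).

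For a unit vector $u$ we have $\sum_k|u^*T_{lk}u|^2\le(2l+1)/d$. Hence $\|A_l\|_2^2\le(2l+1)\langle A\rangle^2$. The pairs with $\min(l,n)<y^{-0.4}$ therefore contribute the last term of (3.6).

Call $l$ *exceptional* if $l\le y^{0.35}d$ or $\nu\le y^{0.35}d$. Suppose that $l$ is not exceptional and $n\ge y^{-0.4}$. Lemma 1, with the indices exchanged if $n>l$, gives $|r_n(l)|\lesssim y^{c_0/20}$.

It remains to bound the mass of the exceptional components. Label matrix entries by eigenvalues $k,k'$ of $J_z$. Components with $l\le y^{0.35}d$ are supported on $|k-k'|\le\ell$. For $Z\in V_l$,

$$\sum_{i=x,y,z}\|J_iZ+ZJ_i\|_2^2=(\nu^2-1)\|Z\|_2^2 .$$

So a combination of components with $\nu\le y^{0.35}d$ is supported on $|k+k'|\le\ell$, up to a relative error $y^{1/60}$ in norm. In these two regions each block meets boundedly many others, and

$$2\langle PAP'A\rangle\le\langle PAPA\rangle+\langle P'AP'A\rangle.$$

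The exceptional mass is thus $\lesssim\mathcal D_y(A)+y^{1/30}\|A\|_2^2$, which proves (3.6).

For (3.7), consider the positive operator $\mathcal K:Z\mapsto AZA$ on matrices, and let $\Pi_l$ project onto $V_l$. Then

$$\operatorname{Tr}\mathcal K=d^2\langle A\rangle^2,\qquad \operatorname{Tr}\mathcal K\Pi_l\le(2l+1)\|A\|\langle A\rangle.$$

For a fixed axis, the sum of $(\operatorname{tr}PA)^2$ is at most $\operatorname{Tr}\mathcal K\Pi$, where $\Pi$ projects onto the entries with $|k-k'|<\ell$. The average of $\Pi$ over the axis is at most $\sum_l\min(1,2\ell/(2l+1))\Pi_l$. Splitting this sum at $l=dy^{0.32}$ gives (3.7). ∎

From now on $\gamma=\min(c_1/2,1/100)$ and $\varsigma=\gamma/200$.

### 3.2 Starting from the tree

Define

$$G_n(\zeta)=(H_n-\zeta)^{-1},\qquad F_n(\eta)=|G_n(E_d+i\eta)|,\qquad \Phi_n(\eta)=\mathbb E_X\langle(F_n(\eta)X)^4\rangle,$$

where $X$ is an independent copy of $X_b$. Hats denote the corresponding objects in the free group, with the limiting weights and energy, and with a further generator for $X$. Write $m=m(E+i0)$ and $v=\operatorname{Im}m$.

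**Lemma 3.** *The measure $\mu$ has a bounded density. The limit $m_Y=\lim_{y\downarrow0}\langle\hat G(E+iy)Y\rangle$ exists, and we put $\kappa_Y=\operatorname{Im}m_Y/v$. Moreover $\langle\hat G_n(\zeta)Y\rangle\to m_Y$ as $\zeta\to E$ with $|\operatorname{Re}\zeta-E|+t_n=O(\operatorname{Im}\zeta)$. For large $n$ and small $\eta$, $\hat\Phi_n(\eta)\lesssim\eta^{-1}\log^2(1/\eta)$.*

*Proof.* We use the usual recursion on the tree [15]. Let $u_b(z)$ be the Green function at the root of a branch entered through $g_b$, and put $\vartheta_b=a_bu_b/\sqrt2$. Then $m(z)=u_b/(1-\vartheta_b^2)$. The entry of $\hat G$ at a reduced word is $m(z)$ times the product of $-\vartheta_b$ over its letters.

These entries are square summable. Hence $|\vartheta_b|<1$, and $\min(|\vartheta_b|,|\vartheta_{b'}|)^2<1/3$ for $b\ne b'$. Using two non-zero weights shows that $m(z)$ is bounded. The same bound holds for $\langle\hat G_n\rangle$ when $n$ is large. It also follows that $u_b=m(z)+O(a_b^2)$.

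Eliminating the branches with $b>n$ gives, for large $n$,

$$\langle\hat G(z)Y\rangle=\langle\hat G_n(z_n')Y\rangle,\qquad z_n'=z+\sum_{b>n}a_b^2u_b(z)=z+t_n(m(z)+o(1)).$$

For small $a_b$, $u_b$ is a continuous function of $m(z)$. So $z_n'$ has a limit in the upper half-plane as $z=E+iy\to E$, and $m_Y$ exists.

Adding a constant, assume $Y\ge0$, and put $\eta=\operatorname{Im}\zeta$. Along a subsequence with $t_n/\eta\to t'$, the Herglotz functions $u\mapsto\langle\hat G_n(E+\eta u)Y\rangle$ tend to $m_Y$ on the ray $t'm+i\mathbb R_+$. By Vitali's theorem they do so locally uniformly.

Finally, $\hat X$ is free from $\hat F_n$, and its first four free cumulants are $0,1,0,-1/2$. Hence $\hat\Phi_n\le2\langle\hat F_n\rangle^2\langle\hat F_n^2\rangle$ [16], and the bounded density gives the last claim. ∎

At a fixed distance from the real axis, $\langle G_nY\rangle$ and $\Phi_n$ converge in probability to their free values, locally uniformly in $\zeta$ and uniformly in $n$. For fixed $n$ this holds because a non-trivial word in the $g_b$ is almost surely different from $\pm1$, so its normalised character tends to zero. Uniformity in $n$ follows because both quantities are Lipschitz in $H_n$ for $\|\cdot\|_2$, and Doob's inequality gives $\mathbb E\sup_{n\ge J}\|H_n-H_J\|_2^2\lesssim t_J$.

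### 3.3 Adding a single loop

Let $H=\tilde H$ be Hermitian, and put $G=(H-\zeta)^{-1}$, $F=|G|$ and $\eta=\operatorname{Im}\zeta$. Write

$$h=a^2/\eta,\qquad \epsilon_\eta=\eta^{0.95\gamma},\qquad \|A\|_\eta=\|A\|_1+\eta^{1/2}\|A\|_2.$$

**Lemma 4.** *Suppose that*

$$|a|\lesssim\eta^{1-\varsigma},\quad \|F\|_2^2\lesssim\eta^{-1},\quad \langle F\rangle\lesssim\log(1/\eta),\quad \mathbb E\langle(FX)^4\rangle\lesssim\eta^{\gamma-2}.$$

*Then $G^+=(H+aX-\zeta)^{-1}$ satisfies*

$$G^+=G-aGXG+\mathcal R,\qquad \mathbb EG^+=G+a^2\langle G\rangle G^2+\frac{ca^2}dG^3+\mathcal E,$$

*with $\mathbb E\|\mathcal R\|_\eta^2\lesssim h\epsilon_\eta$ and $\|\mathcal E\|_\eta^2\lesssim h^2\epsilon_\eta$.*

*Proof.* Write $G=F^{1/2}UF^{1/2}$ with $U$ unitary, $G^+=F^{1/2}\Gamma F^{1/2}$, and $Z=aF^{1/2}XF^{1/2}$. The identity

$$G^+=G-aGXG+a^2GXG^+XG\tag{3.8}$$

and $\|G^+\|\le1/\eta$ give $\|\Gamma\|\lesssim(1+|a|/\eta)^2\lesssim\eta^{-2\varsigma}$. By (3.1) and $\Gamma=U-UZ\Gamma$,

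$$\mathcal R=F^{1/2}U(Z\Gamma Z)UF^{1/2},\qquad\mathcal E=-F^{1/2}U\,\mathbb E[ZUZ\Gamma Z]\,UF^{1/2}.$$

Hölder's inequality gives

$$\mathbb E\|Z\Gamma Z\|_2^2\lesssim\eta^{-4\varsigma}a^4\eta^{\gamma-2}\lesssim h\eta^{1+\gamma-6\varsigma}.$$

By (3.1), $\|\mathbb EZ^2\|\lesssim h\log(1/\eta)$, and by Cauchy–Schwarz

$$\|\mathbb E[ZUZ\Gamma Z]\|_2^2\le\|\mathbb EZ^2\|\;\mathbb E\|Z\Gamma Z\|_2^2.$$

The lemma follows, since $\|F^{1/2}MF^{1/2}\|_\eta\lesssim\eta^{-1/2}\|M\|_2$ for every $M$. ∎

### 3.4 Descending through the scales

Choose $C_1$ so that $|u-m|\le v/2$ implies $|\operatorname{Re}u|\le\frac12C_1\operatorname{Im}u$ and $\operatorname{Im}u\ge2/C_1$. Put $f_n=\langle G_n\rangle$, $f_n^Y=\langle G_nY\rangle$ and

$$\mathcal C_n=\{\zeta:\ |\operatorname{Re}\zeta-E_d|\le C_1\operatorname{Im}\zeta,\ \ K/d+t_n/C_1\le\operatorname{Im}\zeta\le y_0\}.$$

Call the time $n$ *good* if, throughout $\mathcal C_n$,

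$$|f_n(\zeta)-m|\le\varepsilon,\qquad\Phi_n(\operatorname{Im}\zeta)\le(\operatorname{Im}\zeta)^{\gamma-2}.\tag{3.9}$$

The constant $\varepsilon<v/4$ depends only on $m$ and $\gamma$, and is fixed in Step 2 below. We then choose $y_0$, by Lemma 3, so that the free quantities satisfy (3.9) with a factor four to spare.

Constants $C_*$ depend only on $m$. Other constants may depend on $\varepsilon$, $y_0$, $Y$ and the weights, but not on $d$, $K$, $\delta$ or $y_1$.

Suppose that $n$ is good and $E_d+i\eta\in\mathcal C_n$. Then $\|F_n(\eta)\|_2^2\lesssim1/\eta$. Bounding $F_n(\eta)$ by a dyadic sum of the $\operatorname{Im}G_n(E_d+iy)$ gives $\langle F_n(\eta)\rangle\lesssim\log(1/\eta)$. If $|\operatorname{Re}\zeta-E_d|\lesssim\operatorname{Im}\zeta\asymp\eta$, then $|G_n(\zeta)|\asymp F_n(\eta)$. Since $\langle(FX)^4\rangle$ is increasing in $F\ge0$, Lemma 4 applies at every such $\zeta$, with $a=a_{n+1}$. By (3.2), $h\lesssim\eta^{1/2}$.

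**Proposition 5.** *Let $K$ be large and $\delta>0$. There is $y_1>0$ such that, for large $d$, the following holds with probability at least $1-\delta-CK^{-2/3}$. All times are good, and*

$$|f_n^Y(\zeta)-m_Y|\le\delta+C(d\operatorname{Im}\zeta)^{-2/3}\qquad(\zeta\in\mathcal C_n,\ \operatorname{Im}\zeta\le y_1).\tag{3.10}$$

*Proof.* Take $\delta\le\varepsilon/2$. Take $y_1$ so small that $Y$ involves only loops added before any time considered below. By section 3.2, with probability tending to one, (3.9) holds for all $n$ where $\operatorname{Im}\zeta\ge y_1$. On the same event $|f_n^Y-m_Y|\le\delta/2$ where $y_1\le\operatorname{Im}\zeta\le2y_1$. Let $n_\dagger$ be the first time that is not good.

**Step 1: the resolvent.** For dyadic $\eta\in[K/2d,y_1]$, consider the times $k<n_\dagger$ with $t_k\le4C_1\eta$, and put

$$D_k(\zeta)=f_{k+1}^Y(\zeta)-f_k^Y(\zeta)-a_{k+1}^2f_k(\zeta)\,\partial_\zeta f_k^Y(\zeta).$$

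Let $u=(d\eta)^{-1}+\eta^{\gamma/3}$. On the box $|\operatorname{Re}\zeta-E_d|\le8C_1\eta$, $\eta/2\le\operatorname{Im}\zeta\le8\eta$, Lemma 4 and (3.1) show that $D_k$ has conditional mean $O(hu)$ and conditional variance $O(hu^2)$. The sum of $h$ over these times is bounded. By Doob's inequality, the maximal partial sum of the $D_k$ has second moment $O(u^2)$ at each point of the box.

The partial sums are analytic in $\zeta$, so we can integrate over the box and use Cauchy's estimates. Outside probability $O(u^{2/3})$, all partial sums, and $\eta$ times their derivatives, are at most $u^{2/3}$ on the inner box $|\operatorname{Re}\zeta-E_d|\le4C_1\eta$, $\eta\le\operatorname{Im}\zeta\le4\eta$. The total exceptional probability is $O(K^{-2/3}+y_1^{\gamma/5})$.

Now let $n\le n_\dagger$ and $\zeta_n\in\mathcal C_n$ with $\operatorname{Im}\zeta_n<y_1$. Run backwards,

$$\zeta_k=\zeta_{k+1}+a_{k+1}^2f_k(\zeta_{k+1}),$$

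until the imaginary part reaches $y_1$. The point $\zeta_{k+1}$ lies within $a_{k+1}^2/C_1$ of $\mathcal C_k$, and $k$ is good. Hence $|f_k(\zeta_{k+1})-m|\le2\varepsilon$, and so $\zeta_k\in\mathcal C_k$. Taylor's formula gives

$$f_{k+1}^Y(\zeta_{k+1})-f_k^Y(\zeta_k)=D_k(\zeta_{k+1})+O(h^2).$$

The path crosses each dyadic layer once, with length $O(\eta)$. Summation by parts bounds the contribution of a layer by $O(u^{2/3})$. Summing over the layers proves (3.10) for $n\le n_\dagger$. Applied also to $Y=1$, this proves the first inequality in (3.9) at time $n_\dagger$.

**Step 2: the fourth moment.** For dyadic $y\in[2K/d,y_1^{1/2}]$ put

$$z_n=E_d+iy+t_nm,\qquad\eta_n=\operatorname{Im}z_n,\qquad A_n=\operatorname{Im}G_n(z_n).$$

Start at the first time $n'$ with $\eta_{n'}\le y^{0.6}$. For $n'\le n<n_\dagger$, apply Lemma 4 to $G=G_n(z_{n+1})$, with $\eta=\eta_{n+1}$.

Since $z_n=z_{n+1}+a^2m$, we have $G_n(z_n)=G+a^2mG^2+O(a^4|G|^3)$. Also $|G|^2\asymp A_n/\eta$ and $|\langle G\rangle-m|\le\varepsilon$, while $h$ and $1/(d\eta)$ are at most $\varepsilon$. The conditional mean of $A_{n+1}$ is therefore

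$$\mathbb E_nA_{n+1}=\bar A+\operatorname{Im}\mathcal E,\qquad(1-C_*\varepsilon h)A_n\le\bar A\le(1+C_*\varepsilon h)A_n .\tag{3.11}$$

For the linear fluctuation, (3.1) gives

$$\mathbb E|\langle PGXG\rangle|^2\le\frac{C_*\langle PA_nPA_n\rangle}{d^2\eta^2},\qquad\mathbb E\|PGXGP\|_2^2\le\frac{C_*\langle PA_n\rangle^2}{\eta^2}.$$

In the second bound, the time-reversal term is handled by $\operatorname{tr}MM'\le\operatorname{tr}M\operatorname{tr}M'$ for positive matrices.

Split each quadratic form into its value at the mean and a variance. In the first part use monotonicity and $(x+x')^2\le(1+\varepsilon h)x^2+(1+1/(\varepsilon h))x'^2$. This gives

$$\mathbb E_n\mathcal Q_y(A_{n+1})\le(1+C_*\varepsilon h)\mathcal Q_y(A_n)+\frac{C_*h}{d^2\eta}\mathcal D_y(A_n)+Ch\epsilon_\eta,$$

$$\mathbb E_n\mathcal D_y(A_{n+1})\le(1+C_*\varepsilon h)\mathcal D_y(A_n)+\frac{C_*h}{\eta}\mathcal Q_y(A_n)+\frac{Ch\epsilon_\eta}\eta.$$

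For $K\ge1/\varepsilon$ we have $1/(d^2\eta)\le\varepsilon^2y$. Hence $\mathcal W_n=\mathcal Q_y(A_n)+\varepsilon y\mathcal D_y(A_n)$ satisfies

$$\mathbb E_n\mathcal W_{n+1}\le(1+C_*\varepsilon h)\mathcal W_n+Ch\epsilon_\eta .$$

Note that $vh=(\eta_n-\eta_{n+1})/\eta_{n+1}$. Fix $\varepsilon$ so small that the product of the factors $1+C_*\varepsilon h$ between times $k$ and $n$ is at most $(\eta_k/\eta_n)^{0.01\gamma}$.

By (3.7), $\mathcal W_{n'}\lesssim y^{0.01}$, and the error terms sum to $O(y^{0.57\gamma})$. The maximal inequality for non-negative supermartingales gives

$$\mathbb P\Big(\max_{n'\le n\le n_\dagger}\mathcal W_n>y^{0.55\gamma}\Big)\lesssim y^{0.01\gamma}.$$

The sum of these probabilities over dyadic $y$ tends to zero with $y_1$.

Suppose that none of these events occurs. Let $n=n_\dagger$ and $E_d+i\eta\in\mathcal C_n$ with $\eta\le y_1$. Functional calculus gives

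$$F_n(\eta)\lesssim1+\sum_y\operatorname{Im}G_n(E_d+iy+t_nm),$$

where the sum runs over dyadic $y$ from $2\eta$ to a small multiple of $y_0$. For $y\le\eta^{1/2}$, the summand has $\mathcal D_\eta\le\mathcal D_y\lesssim y^{0.55\gamma-1}$. For larger $y$ it has $\mathcal D_\eta\lesssim1/y$, by Step 1. The triangle inequality gives $\mathcal D_\eta(F_n(\eta))\lesssim\eta^{0.55\gamma-1}$. By (3.6),

$$\Phi_n(\eta)\lesssim\eta^{1.1\gamma-2}+\eta^{c_1-2}+\eta^{-9/5}\log^2(1/\eta).$$

For small $y_1$ this is less than $\eta^{\gamma-2}$. So $n_\dagger$ is good, which is a contradiction. ∎

*Proof of Theorem 3(b).* Subtract a constant so that $\kappa_Y=0$. Repeat Step 2 with $y=2K/d$ and the form $\mathcal D(A)=\langle AYAY\rangle$. Start when $\eta_n$ falls below $y_1/2$, and stop when (3.9) or (3.10) fails.

This form is non-negative and increasing on positive matrices, and $|\langle AYA'Y\rangle|\lesssim\|A\|_2\|A'\|_2$. So all terms that contain $\mathcal R$ or $\mathcal E$ are $O(h\epsilon_\eta^{1/2}/\eta)$.

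The remaining variance is $a^2$ times a combination of the terms

$$\mathbb E\langle G'XG'YG''XG''Y\rangle=\langle G'YG''\rangle\langle G''YG'\rangle+O\big(\mathcal D(A_n)/(d\eta^2)\big),$$

where $G',G''\in\{G,G^*\}$ and the implied constant is absolute. By (3.10) and Cauchy's estimate, $\eta|\langle G'YG''\rangle|\lesssim\delta+(d\eta)^{-2/3}$. With (3.11) we obtain

$$\mathbb E_n\mathcal D(A_{n+1})\le(1+C_*\varepsilon h)\mathcal D(A_n)+\frac{Ch}\eta\big(\delta^2+(d\eta)^{-4/3}+\epsilon_\eta^{1/2}\big).$$

Iterate to the final time. On the event of Proposition 5, $y\mathcal D$ then has expectation $\lesssim\delta^2+K^{-4/3}+o(1)$. For $x\le K$ we have $\operatorname{Im}G(E_d+iy)\ge P/(2y)$, so $\operatorname{tr}(PYP)^2\lesssim Ky\mathcal D$. Taking $\delta=1/K$ and letting $K\to\infty$ proves the claim. ∎

### 3.5 Replacing the weakest loops

Put $x_j=N(\lambda_j-E_d)$ and

$$S(z)=\langle G(E_d+z/N)\rangle=\sum_j\frac1{x_j-z}.$$

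By Proposition 5 these random Herglotz functions are tight. Every limit point satisfies

$$S(yu)\to m\quad\text{in probability as }y\to\infty,\tag{3.12}$$

locally uniformly in $\operatorname{Im}u>0$, by Vitali's theorem. Moreover, with $K=\log d$ all times are good with probability tending to one.

Let $n_0$ be the first time with $t_{n_0}\le(\log d)/d$. By (3.2), $T=Nt_{n_0}\to\infty$.

**Lemma 6.** *The functions $S$ for $H$ and for $H_{n_0}+\sqrt{t_{n_0}}\,W$ have the same limit points in law.*

*Proof.* Let $\Psi$ be a smooth, compactly supported function of finitely many values of $S$. Telescope $\mathbb E\Psi(H_k+\sqrt{t_k}W)$ from $k=n_0$, stopping at $n_\dagger$. Stopping costs $o(1)$.

Step $k$ compares the perturbations $a_kX$ and $a_kW'$ of $H'=H_{k-1}+\sqrt{t_k}W$, where $k-1$ is good and $W'$ is an independent copy of $W$. By (3.1) the Taylor terms of order at most two agree.

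Put $\eta=d^{\varsigma-1}$, $\zeta=E_d+i\eta$ and $F=F_{k-1}(\eta)$. Chevet's inequality and Gaussian concentration [17] give

$$\|F^{1/2}WF^{1/2}\|\lesssim(\eta^{-1}\log d)^{1/2},\qquad\|W\|\le3,$$

and likewise for $W'$. The exceptional probability is smaller than any power of $d$. We may ignore it, since the third derivatives are always at most $|a_k|^3d^C(1+\|W'\|)^3$.

Since $t_k\log d\ll\eta$, we have $\|F^{-1/2}(H'-\zeta)^{-1}F^{-1/2}\|\le2$. Let $X'$ be $X$ or $W'$, and let $G$ be the resolvent of $H'+ua_kX'$ with $0\le u\le1$. By (3.8), $\|F^{-1/2}G(\zeta)F^{-1/2}\|\lesssim d^{2\varsigma}$. For $w=E_d+z/N$, use

$$G(w)=G(\zeta)+(w-\zeta)G(\zeta)\big(1+(w-\zeta)G(w)\big)G(\zeta)$$

and $|G(\zeta)|^2=\operatorname{Im}G(\zeta)/\eta$. This gives $\|F^{-1/2}G(w)F^{-1/2}\|\lesssim d^{3\varsigma}$.

With $Z=a_kF^{1/2}X'F^{1/2}$, the $j$-th derivative of $S(z)$ in $u$ is thus $\lesssim d^{3\varsigma(j+1)}\|Z\|^j\log d$. The third derivative of $\Psi$ is $\lesssim d^{19\varsigma}\|Z\|^3$. For $X'=X$,

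$$\mathbb E\|Z\|^3\le(\mathbb E\operatorname{tr}Z^2)^{1/2}(\mathbb E\operatorname{tr}Z^4)^{1/2}\lesssim a_k^2\,d\,\eta^{\gamma/2-\varsigma}\log d.$$

For $X'=W'$ we have $\mathbb E\|Z\|^3\lesssim(a_k^2\eta^{-1}\log d)^{3/2}\lesssim a_k^2\,d\,\eta^{1/5}$. Since $d\sum_{k>n_0}a_k^2\le\log d$, the total error is $O(d^{23\varsigma-\gamma/2})$, which tends to zero. ∎

### 3.6 Identifying the limit

We use the following result [12, Theorem 1.5]. Let $\beta>0$ be rational. Let $S$ be a random Herglotz function whose spectral measure is a locally finite sum of unit point masses, and whose values have finite moments of all orders. Suppose that, for all non-real $z,w_1,\dots,w_p$ and all $p\ge0$,

$$\mathbb E\Big[\Big(S(z)^2+1+\big(\tfrac2\beta-1\big)S'(z)\Big)\prod_jS(w_j)+\frac2\beta\sum_j\partial_{w_j}\frac{S(z)-S(w_j)}{z-w_j}\prod_{i\ne j}S(w_i)\Big]=0.\tag{3.13}$$

Then its poles form the $\mathrm{Sine}_\beta$ process of density $1/\pi$.

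By Lemma 6 we may work with $H_{n_0}+\sqrt{t_{n_0}}W$. Integrating out its eigenvectors and $H_{n_0}$ shows that the $x_k$ have density

$$p(x)\propto\prod_{k<l}|x_k-x_l|^\beta\exp\Big(-\frac\beta{4T}\sum_kx_k^2+\frac\beta2U(x)\Big).$$

Here $U$ is symmetric. It is also convex, because $e^{\beta U/2}$ is an average of exponentials of linear functions. Hence $u_k=\partial_kU-2\operatorname{Re}m$ increases with $x_k$. Put

$$\Delta(z)=\sum_k\frac{u_k}{x_k-z}+|m|^2-\frac NT,$$

$$L(z)=(S-m)(S-\bar m)+\big(\tfrac2\beta-1\big)S'+\frac{zS}T-\Delta(z).$$

The vector field $\xi_k=(x_k-z)^{-1}$ satisfies $p^{-1}\operatorname{div}(p\xi)=-\beta L/2$. Integration by parts gives

$$\mathbb E[L(z)\Psi]=\frac2\beta\,\mathbb E\sum_k\frac{\partial_k\Psi}{x_k-z}.\tag{3.14}$$

We must show that $\Delta$ vanishes in the limit.

For a real field $\xi$ that is tangent to the walls $x_k=x_l$, a second integration by parts gives

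$$\mathbb E\big(p^{-1}\operatorname{div}(p\xi)\big)^2=\mathbb E\big[\operatorname{tr}(D\xi)^2-\xi^T(\operatorname{Hess}\log p)\xi\big].$$

Apply this to the real and imaginary parts of $\chi(S(z))/(x_k-z)$, where $\chi$ is a smooth cutoff. Drop $\operatorname{Hess}U\ge0$, and use $\sum|x_k-z|^{-2}=\operatorname{Im}S/y$ with $y=\operatorname{Im}z$. The result is

$$\mathbb E|\chi(S(z))L(z)|^2\le C_\chi\big(y^{-2}+y^{-4}+(Ty)^{-1}\big).\tag{3.15}$$

Call a quantity *small* if it tends to zero in probability as $d\to\infty$ and then $y\to\infty$. By (3.12) and (3.15), $\Delta(iy)$ and $\Delta(2iy)$ are small. Put

$$\varpi_k=\frac{y^3}{(x_k^2+y^2)(x_k^2+4y^2)}.$$

The sums $\sum\varpi_ku_k$ and $\sum\varpi_ku_kx_k/y$ are multiples of $\operatorname{Im}(2\Delta(iy)-\Delta(2iy))$ and $\operatorname{Re}(\Delta(iy)-\Delta(2iy))$, so they are small. By (3.12), with high probability $\sum\varpi_k(1+|x_k|/y)\lesssim1$, and each of the intervals $\pm[y,2y]$ carries $\varpi$-mass of order one. Hence

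$$\sum_{k,l}\varpi_k\varpi_l(u_k-u_l)(x_k-x_l)/y$$

is small. All its terms are non-negative.

Let $u_0$ be the value of $u_k$ at the point nearest the origin. Restrict $x_l$ to $[-2y,-y]$ and $x_k$ to $[y,\infty)$, and then use the mirror image. By monotonicity, both

$$\max_{|x_k|\le y}|u_k-u_0|\qquad\text{and}\qquad\sum_{|x_k|>y}|u_k-u_0|\frac{y^2}{|x_k|^3}$$

are small. Since $\sum\varpi_ku_k$ is small, so is $u_0$. In particular, the maximum of $|u_k|$ over any fixed interval tends to zero in probability as $d\to\infty$. Now

$$\Delta(z)=\operatorname{Re}\Delta(iy)+\frac zy\operatorname{Im}\Delta(iy)+\sum_k\frac{u_k(z^2+y^2)}{(x_k-z)(x_k^2+y^2)}.$$

For fixed $z$, the terms with $|x_k|\le y$ vanish as $d\to\infty$, and the rest is small. So $\Delta(z)\to0$ in probability.

Take $\Psi$ to be a smooth, compactly supported function of $S(z)$ and finitely many other values of $S$. The bound (3.15) gives uniform integrability. The right side of (3.14) is expressed through divided differences of $S$. Thus (3.14) passes to every limit point, with

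$$L=Q+\big(\tfrac2\beta-1\big)S',\qquad Q=(S-m)(S-\bar m).$$

To obtain moments, take $\Psi=\bar Q\psi$ with $\psi=(1+|S(z)|^2)^q(1+\delta|S(z)|^2)^{-q-3}$. This is allowed by dominated convergence. The derivatives and divided differences involved are $O(|S(z)|)$, so

$$\mathbb E|Q|^2\psi\le C_{q,z}\,\mathbb E(1+|S(z)|)^3\psi.$$

Since $|Q|^2\asymp|S|^4$ for large $|S|$, letting $\delta\to0$ shows that all moments are finite. Polynomial $\Psi$ are therefore allowed, and $(S(z/v)-\operatorname{Re}m)/v$ satisfies (3.13). Its poles are the points $vx_k$, and $v=\pi\rho(E)$. This proves Theorem 3(a). ∎

### 3.7 Returning to the graph

*Proof of Theorem 1.* If $a_n\asymp n^{-\alpha}$, then $t_n\asymp n^{1-2\alpha}$. So (3.2) holds for $\alpha\le\alpha_0:=1+\varsigma$, and part 1 follows.

For part 2, view the unfolded levels from a uniform point of $[0,N]$. Averaged over this point and the $g_b$, the process converges to $\mathrm{Sine}_\beta$ by part 1. Conditionally on the $g_b$, its law is asymptotically translation invariant. Every limit point of this random law is therefore a random stationary law with mean $\mathrm{Sine}_\beta$.

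The process $\mathrm{Sine}_\beta$ is ergodic, as its Pfaffian correlation functions factorise at large separation. So the random law equals $\mathrm{Sine}_\beta$ almost surely. The gap containing the origin then shows that the size-biased spacing distribution converges in probability. Removing the bias gives vague convergence on $(0,\infty)$ to a probability measure, and hence weak convergence. ∎

*Proof of Theorem 2.* Order the loops by increasing $|\sin\phi_b|$. We can couple all values of $B$ so that

$$|\sin\phi_n|=\sin\frac{\pi\Lambda_n}{2\Lambda_{B+1}},$$

where $\Lambda_n$ is a sum of $n$ independent standard exponentials. The signs of $\sin\phi_n$ and $\cos\phi_n$ are independent fair signs, the same for all $B$. Put

$$a_n=\frac{\sqrt2}{B\sin\phi_n},\qquad E_d=\sqrt2\sum_na_n\cos\phi_n,\qquad H'=\sum_na_n^2\Big(1-\frac{\cos\phi_n}{\sqrt2}X_n\Big).$$

Almost surely $|a_n|\asymp1/n$ uniformly in $n\le B$, and the weights converge in $\ell^2$. Since $B\ge d$, (3.2) holds. The sum $E_d$ has independent signs and converges in probability to some $E$. Passing to subsequences, we may assume that it converges almost surely. For bounded $x$, (2.1) gives

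$$\mathcal M\Big(\frac x{BN}\Big)=H-E_d-\frac xNH'+O(d^{-2}).$$

Condition on the phases and suppose that $E$ is a bulk energy. The matrix $H'$ is approximated in norm, uniformly in $d$, by its first $J$ terms, whose coefficients converge. Since $Y\mapsto\kappa_Y$ is a state, Theorem 3(b) extends to $H'$, with a constant $\kappa$. Each term of $H'$ is non-negative, and Kesten's bound $\|\hat X_1\pm\hat X_2\|/\sqrt2=\sqrt3<2$ [18] shows that $\kappa>0$.

The matrix $\mathcal M(\theta)$ is strictly decreasing, so eigenphases are counted by the change in its number of negative eigenvalues. Let $P$ be the spectral projection of $H$ onto $|\lambda-E_d|\le K/d$, with $K$ large. On the complement of its range, $\mathcal M$ has the inertia of $H-E_d$ and an inverse of norm $O(d/K)$. The Schur complement is

$$P(H-E_d-\kappa x/N)P+O(1/(Kd))+o(1/d).$$

Letting $d\to\infty$ and then $K\to\infty$, the points $BN\theta_j$ have the same limit as $N(\lambda_j-E_d)/\kappa$. By Theorem 3(a), the limit of $BN\theta_j/\pi$ is $\mathrm{Sine}_\beta$ with density

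$$\varrho=\pi\kappa\rho(E).$$

Set $\varrho=0$ when $E$ is not a bulk energy. To treat this case, condition instead on the $\Lambda_n$, the signs of $\sin\phi_n$ and the $g_n$. This fixes $H$ and leaves the signs in $E_d$ independent. The characteristic function of $E_d$ is a product of cosines. The factors with $C|u|\le n\le B/2$ bound it by $Ce^{-|u|/C}$ for $|u|\le B/C'$. Esseen's inequality [19] gives

$$\sup_\lambda\mathbb P(|E_d-\lambda|\le x/d)\lesssim x/d\qquad(x\ge1).$$

Hence, for a closed set $\mathcal N$, the probability that an eigenvalue of $H$ in $\mathcal N$ lies within $x/d$ of $E_d$ is $\lesssim x\mu(\mathcal N)+o(1)$.

The non-bulk energies form a $\mu$-null set. Approximate it from inside by compact sets with respect to the law of $E$, and take for $\mathcal N$ small closed neighbourhoods of these. It follows that the limit process is empty when $\varrho=0$.

Finally, the same bound on the characteristic function shows that, given the weights, $E$ has a real-analytic density. This density is positive almost everywhere, and the bulk has positive Lebesgue measure. So $\mathbb P(\varrho>0)>0$. ∎
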